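# Loop groups and twisted equivariant topological modular forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every simply connected compact Lie group $G$ we construct the twists of genuine $G$-equivariant $\mathrm{TMF}$ by $H^4(BG;\mathbb Z)$ and prove that they are unique. We compute the twisted theory of a point, with no primes inverted, and identify it over the Tate curve with the characters of the loop group. As applications we prove the $E_8$ conjecture of Tachikawa and Yamashita and attach equivariant classes to all unimodular lattice vertex superalgebras. We also show that four specific vertex superalgebras give generators of the invisible torsion of $\mathrm{TMF}$ in degrees $-28,-30,-31,-32$.

## 1. Introduction

### 1.1 What was known

Equivariant elliptic cohomology is expected to be to loop groups what equivariant K-theory is to compact groups. Over $\mathbb C$ or the Tate curve this goes back to Grojnowski, Ando and Ganter [Gr, An, Ga]. Lurie announced an integral theory twisted by levels, without proofs [Lu, §5]. For $\mathrm{TMF}$, the best results I know are the following.

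- Gepner–Meier and Gepner–Linskens–Pol [GM, GLP] construct the untwisted theory, and [GM] computes it for tori.
- Lin–Yamashita [LY] treat twists by representations, with computations and string orientations for groups of unitary and symplectic type.
- Gukov–Krushkal–Meier–Pei [GKMP] sketch twists for tori and attach a class in $\pi_*\mathrm{TMF}$ to a unimodular lattice. They conjecture that it refines the theta function.

Write $\eta(q)$ for Dedekind's function, $\eta$ for the Hopf map, and
$$A_d=\ker\big(\Phi:\pi_d\mathrm{TMF}\to\pi_d KO((q))\big).$$
Tachikawa and Yamashita make three conjectures [TY, §§1.4–1.5, App. A].

**(C1)** The class $e_8\in\pi_{-16}\mathrm{TMF}$ with image $c_4/\Delta$ lifts to $E_8$-equivariant $\mathrm{TMF}$ at level 1. The character of the lift is $\eta(q)^{-16}$ times that of the basic representation.

**(C2)** A holomorphic vertex operator superalgebra (VOSA) of central charge $n/2$ containing $\hat{\mathfrak g}_k$ gives a class in $\mathrm{TMF}_G^{n+k}(\mathrm{pt})$. Its image in $KO((q))$-theory is $\eta(q)^{-n}[\mathbb W]$, where $\mathbb W$ is the canonically twisted module.

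**(C3)** The groups $A_{-28},A_{-30},A_{-31},A_{-32}$ are generated by the classes of four specific VOSAs.

The level 1 twist of $E_8$ does not come from a representation, so even the group in (C1) was not available in [TY]. They construct an $SU(2)^2$-equivariant lift of $e_8$, and show that two classes derived from $e_8$ generate $A_{-28}$ and $A_{-31}$. There is physical evidence for (C3) in [TZ, TYo]. The recent application to $\mathrm{TMF}$ in [LS] is conditional on the existence of lifts.

### 1.2 Results

Throughout, $G$ is a simply connected compact Lie group with maximal torus $T$ and Weyl group $W$. A *twist* is a rigidified line bundle on the elliptic cohomology of $\mathbf BG$; the precise definition is in §2.2.

**Theorem A.** *The space of twists of $G$ is the discrete group $H^4(BG;\mathbb Z)$. Thus each level $k$ canonically determines an invertible module $\mathrm{TMF}^k_G$ over the genuine $G$-spectrum $\mathrm{TMF}_G$, multiplicatively in $k$ and naturally in $G$. Moreover:*

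1. *For every real representation $V$, we have $\mathrm{TMF}_G\wedge S^{V-\dim V}\simeq \mathrm{TMF}_G^{p_1(V)/2}$.*
2. *The Borel completion of $\mathrm{TMF}_G^k$ is the twisted theory of Ando–Blumberg–Gepner [ABG].*

Let $M(G,k)$ be the $G$-fixed points, so that $\mathrm{TMF}_G^{n+k}(\mathrm{pt})=\pi_{-n}M(G,k)$. Let $\mathcal M$ be the moduli stack of elliptic curves over $\mathbb Z$, with Hodge bundle $\omega$. We identify $\mathrm{TMF}$-modules with quasi-coherent sheaves on its spectral refinement [MM].

**Theorem B.** *Let $G$ be simple, with dual Coxeter number $h$.*

1. *For $k\ge0$, $M(G,k)$ is a vector bundle, and its sheaf $\pi_0$ is the bundle $\mathcal V_k$ of $W$-invariant theta functions of level $k$. In particular $M(G,0)=\mathrm{TMF}$. Over the Tate curve,*
$$\pi_0\big(M(G,k)\otimes_{\mathrm{TMF}}KU((q))\big)=\bigoplus_\lambda\mathbb Z((q))\,\chi_\lambda ,$$
*where $\chi_\lambda$ runs over the characters of the irreducible positive energy representations of $LG$ at level $k$.*
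2. *$M(G,k)=0$ for $-h<k<0$. The module $M(G,-h)$ is invertible, and the product $M(G,k)\otimes M(G,-k-h)\to M(G,-h)$ is a perfect pairing.*
3. *For $k\geq 0$, the cokernel of $\pi_{2j}M(G,k)\to H^0(\mathcal M,\mathcal V_k\otimes\omega^j)$ is killed by $24$.*

Let $L$ be a positive definite unimodular lattice of rank $r$, with characteristic vector $w$. Let $G_L$ be the simply connected group whose roots are the vectors of norm 2. Put
$$\vartheta_L=\sum_{\lambda\in L}(-1)^{\lambda^2}q^{(\lambda+w/2)^2/2}e^{\lambda+w/2}.$$

**Theorem C.** *There is a class $\theta_L\in\pi_{-2r}M(G_L,1)$ with character $\vartheta_L/\eta(q)^{3r}$. For $L=E_8$ it lifts $e_8$ and is an equivalence*
$$\Sigma^{-16}\mathrm{TMF}\simeq M(E_8,1).$$

This proves (C1). Along the way we construct the line bundles sketched in [GKMP] and prove their theta function conjecture (Proposition 5.2).

**Theorem D.** *For $n=28,30,31,32$, the VOSA named in (C3) has an equivariant class with the predicted character, taken mod 2 when $n=31$. Its underlying non-equivariant class generates $A_{-n}$.*

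**What is not proved.** Conjecture (C2) remains open in general. I read its identity in the completion $KO((q))^n(BG)$ and prove it in these cases:

- lattice VOSAs of even rank;
- the VOSA of central charge $31/2$ in (C3);
- every strongly rational holomorphic VOA, after multiplication by 24.

For lattices of odd rank, including the case $n=30$, I prove the identity only after complexification. Every holomorphic VOSA of central charge at most 16 is a product of free fermions, lattice VOSAs and the VOSA of central charge $31/2$ [HM]. Free fermions are represented by Euler classes. So that whole range is covered, with the same proviso.

**Method.** We show that descent from $T$ to $G$ is faithfully flat descent to Looijenga's weighted projective *stack*, even at the torsion primes of $G$. This stack has no higher cohomology of $\mathcal O$. Therefore its line bundles lift uniquely to spectral line bundles.

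## 2. Set-up

### 2.1 Abelian groups

Let $E$ be the universal oriented elliptic curve. For a compact abelian Lie group $A$, put $E_A=\mathrm{Hom}(\hat A,E)$. It is flat over $\mathcal M$, and we use the same symbol for the underlying classical object. Structure maps to $\mathcal M$ are written $f$. For a nonzero character $\chi$ of a torus, $D_\chi$ is the divisor $E_{\ker\chi}$.

We use the following results of [GM, GLP]. The assignment $\mathbf BA\mapsto E_A$ is a functor on the global orbit category of abelian groups. For a presheaf $Y$ on that category, put
$$\mathcal C(Y)=\lim_{\mathbf BA\to Y}\mathrm{QCoh}(E_A).$$
For an $A$-space $X$, let $\mathcal F_A(X)$ be the pushforward of the unit along $X/\!/A\to\mathbf BA$. Thus $\mathcal F_A(A/A')=\mathcal O_{E_{A'}}$. For a *torus* $T$ and finite $T$-complexes:

- $\mathcal F_T$ takes products to tensor products;
- $\mathcal F_T$ commutes with pullback along every map $\mathbf BA\to\mathbf BT$;
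- the reduced value of $\mathcal F_T$ on $S^\chi$ is $\mathcal O(-D_\chi)$.

The global sections are represented by ring $A$-spectra, compatible with restriction. The theory $\mathrm{TMF}_G$ is the right Kan extension from abelian groups.

### 2.2 Twists

Let $H$ be a torus or a simply connected group, with maximal torus $T$. Let $\mathbf B_tH\subset\mathbf BH$ be the image of $\mathbf BT$. It is the realization of the Čech nerve
$$Y_n=(H/T)^n/\!/T .$$
Put $\mathcal C_H=\mathcal C(\mathbf B_tH)=\mathrm{Tot}\,\mathcal C(Y_\bullet)$. This is functorial in $H$.

Let $X$ be a finite $H$-complex. By base change from $T$, the sheaves $\mathcal F_A(X)$ form an object $\mathcal F_H(X)$ of $\mathcal C_H$. The functor $\mathcal F_H$ is symmetric monoidal and inverts representation spheres, so it extends to finite $H$-spectra [GM, App. C].

**Definition.** A *twist* of $H$ is an object $\mathcal L\in\mathcal C_H$ whose restriction to $E_T$ is locally equivalent to $\mathcal O$, together with a trivialization of its restriction to the trivial group. Twists form a connective spectrum $\mathrm{Tw}(H)$.

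The functor $X\mapsto\Gamma(\mathcal F_H(X)\otimes\mathcal L)$ is represented by a genuine $H$-spectrum, with fixed points $M(H,\mathcal L)=\Gamma(\mathcal L)$. A real representation $V$ gives a twist $\mathcal L(V)=\mathcal F_H(S^{\dim V-V})$. If the nonzero weights of $V$ are $\pm\chi_i$, this twist restricts on $E_T$ to $\bigotimes_i\Sigma^{-2}\mathcal O(D_{\chi_i})$.

**Lemma 2.1.** *The trivial twist of $G$ gives the spectrum $\mathrm{TMF}_G$.*

*Proof.* Work over an affine étale $\mathrm{Spec}\,R\to\mathcal M$. We must show that each ring spectrum $R_A$, for $A\subset G$ abelian, is complete for the family of subgroups conjugate into $T$. It suffices to show that the geometric fixed points $\Phi^AR$ vanish whenever $A$ is not conjugate into $T$.

Two commuting elements of $G$ lie in a maximal torus [Bo]. So for such an $A$, the group $\pi_0A$ needs at least three generators. Hence no homomorphism from $\widehat{\pi_0A}$ to the points of an elliptic curve over a field is injective.

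Let $V$ be the sum of the nontrivial characters of $\pi_0A$. Its Euler class vanishes at every point of $E_A$, so inverting it kills $\mathcal O_{E_A}$. Thus $\mathrm{colim}_m(R_A\wedge S^{mV})^A=0$. Since $V^A=0$, this ring maps to $\Phi^AR$. ∎

### 2.3 Theta functions

Write a symmetric bilinear form on the cocharacter lattice of a torus as $b=\sum n_i\,\chi_i\otimes\chi_i$. Let $\Theta_b$ be the classical line bundle $\mathcal O(\sum n_iD_{\chi_i})$, rigidified along the origin.

The curve $E\to\mathcal M$ has no nonzero section. So a rigidified line bundle on $E_T$ is determined by its Néron–Severi class, and $\Theta_b$ depends only on $b$. A level $k$ of $G$ is the same as a $W$-invariant even form $b_k$. The level $p_1(V)/2$ corresponds to $\sum\chi_i\otimes\chi_i$.

We need two results from algebraic geometry.

**(T1) Tate expansions** [FC, Chs. II–III]. Put $w=\sum n_i\chi_i$ and
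$$\sigma(y)=(y^{1/2}-y^{-1/2})\prod_{m\ge1}\frac{(1-q^my)(1-q^m/y)}{(1-q^m)^2}.$$
Let $b$ be positive definite. Multiplication by $\prod\sigma(e^{\chi_i})^{n_i}$ identifies the sections of $\Theta_b$ over $\mathbb Z((q))$ with the series $s\in e^{w/2}\mathbb Z[\hat T]((q))$ such that, for every cocharacter $\lambda$,
$$s(q^\lambda y)=(-1)^{b(\lambda,\lambda)}q^{-b(\lambda,\lambda)/2}e^{-b(\lambda,-)}\,s(y).$$
The *character* of an even-degree class is the series it defines in this way.

**(T2) Looijenga's theorem over $\mathbb Z$.** Let $G$ be simple of rank $r$, and put $\Theta=\Theta_{b_1}$ and $\mathcal V_k=(f_*\Theta^k)^W$. Then $\mathrm{Spec}\bigoplus_{k\geq0}\mathcal V_k$ is an affine space bundle over $\mathcal M$. This is due to Davis [Da, Theorem 1.0.7]; the body of that paper works over any regular base stack, including $\mathcal M$.

The algebra $\bigoplus\mathcal V_k$ is therefore smooth and positively graded, hence locally polynomial on homogeneous generators. Their degrees are locally constant. By the theorem over $\mathbb C$ [Lo] they are the comarks $a_0,\dots,a_r$, whose sum is $h$.

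Let $\mathbb P_G$ be the stack quotient by $\mathbb G_m$ of the complement of the vertex in this cone. It is a bundle of weighted projective stacks $\mathbb P(a_0,\dots,a_r)$. For general $G$, take the product over the simple factors.

The natural map $\pi:E_T\to\mathbb P_G$ is finite, surjective and $W$-invariant, and $\pi^*\mathcal O(k)=\Theta_{b_k}$. It is flat because both sides are regular. The coarse space of $\mathbb P_G$ over $\mathcal M$ is $E_T/W$. For each prime, at least two comarks are not divisible by it. Hence $\mathbb P_G\to E_T/W$ is an isomorphism outside codimension 2.

## 3. Descent from the maximal torus

Work over an affine étale $\mathrm{Spec}\,R\to\mathcal M$. Two homomorphisms $A\to T$ that are conjugate in $G$ are conjugate under $W$. So a $W$-invariant affine open $U\subset E_T$ determines compatible opens of $E_A$ for all $\mathbf BA\to\mathbf B_tG$. Such opens $U$ cover $E_T$.

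Let $\mathcal C(Y_n|U)$ be the corresponding limit of categories, and let $B^n(U)$ be the endomorphism ring of its unit. Then $B^\bullet(U)$ is a cosimplicial $E_\infty$-ring, and
$$B^n(U)=\Gamma\big(U,\mathcal F_T(G/T)^{\otimes n}\big).$$

**Proposition 3.1.** *The rings $B^n(U)$ are flat over $R$. The simplicial scheme glued from the schemes $\mathrm{Spec}\,\pi_0B^\bullet(U)$ is the Čech nerve of $\pi:E_T\to\mathbb P_G$.*

*Proof.* The Bruhat cells of $G/T$ are complex representations of $T$ whose weights are roots. So $\mathcal F_T(G/T)$ is an iterated extension of $|W|$ even line bundles, and it is locally free. This proves flatness.

Consider the two finite locally free algebras
$$\mathcal A=\pi_0\mathcal F_T(G/T),\qquad \mathcal A'=\mathrm{pr}_{0*}\mathcal O_{E_T\times_{\mathbb P_G}E_T}.$$
Both map to $\prod_W\mathcal O_{E_T}$. For $\mathcal A$, restrict to the fixed points $w^{-1}T$. For $\mathcal A'$, restrict to the graphs of the elements $w$. Both maps are generically isomorphisms, hence injective.

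We claim that the images agree. Since $E_T$ is normal, it is enough to check this at a point $x$ of codimension one. This is the familiar reduction to rank one of Kostant–Kumar and Goresky–Kottwitz–MacPherson. Let $O$ be the strict henselization at $x$.

The fixed scheme of $w\in W$ is $E_{T^w}$, whose codimension is the rank of $w-1$. Since $G$ is simply connected, every coroot is an injective homomorphism. So $T^{s_\alpha}=\ker\alpha$, and the fixed scheme of the reflection $s_\alpha$ is exactly $D_\alpha$. Also $D_\alpha\cap D_\beta$ has codimension 2 when $\alpha\ne\pm\beta$. There are thus two cases.

*Case 1: $x$ lies on no $D_\alpha$.* The inertia group of $x$ is trivial, so $\mathcal A'\otimes O=\prod_WO$. Orbits $T/A$ with $x\notin E_A$ do not contribute to the stalk of $\mathcal F_T$ at $x$. Only the fixed points remain, so $\mathcal A\otimes O=\prod_WO$ as well.

*Case 2: $x$ lies on exactly one $D_\alpha$.* Let $I\subset O$ be its ideal. We show that both images equal
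$$\{(u_w): u_w\equiv u_{ws_\alpha}\bmod I\}.$$

For $\mathcal A$, we may replace $G/T$ by the fixed set of $\ker\alpha$. This is a disjoint union of spheres $S^\alpha$, each joining $w^{-1}T$ to $s_\alpha w^{-1}T$. Each sphere contributes $O\times_{O/I}O$.

For $\mathcal A'$, we may replace $\mathbb P_G$ by $E_T/W$. The inertia group is $\{1,s\}$ with $s=s_\alpha$. So $\mathcal A'\otimes O$ is a product of $|W|/2$ copies of $O\otimes_{O^s}O$. The ring $O$ is free over the discrete valuation ring $O^s$ on a basis $1,t$. The ideal of the fixed scheme is then $I=(t-st)$. Hence
$$O\otimes_{O^s}O=O[t']/\big((t'-t)(t'-st)\big)=O\times_{O/I}O .$$
This holds in every characteristic, and the claim follows.

In simplicial degree $n$, both algebras are the $n$th tensor power of $\mathcal A=\mathcal A'$, embedded in $\prod_{W^n}\mathcal O$. Both cosimplicial structures are restricted from that of the action groupoid of $W$ on $E_T$. On the topological side this uses the map to $Y_\bullet$ from the Čech nerve of $\mathbf BT\to\mathbf BN(T)$. So the two structures agree. ∎

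Put $X_H=\mathbb P_H$ if $H$ is simply connected, and $X_H=E_H$ if $H$ is a torus. Let $\widetilde{R\Gamma}$ denote the fibre of restriction to the origin.

**Lemma 3.2.** *There is a fibre sequence of infinite loop spaces*
$$\Omega^\infty F_H\to\mathrm{Tw}(H)\to\mathrm{Pic}^{\mathrm{rig}}(X_H).$$
*The last term is the discrete group of rigidified classical line bundles. The spectrum $F_H$ is the limit of a tower with layers $\Sigma^{2j+1}\widetilde{R\Gamma}(X_H,\omega^j)$, $j\ge1$. If $F_H=0$, the second map is an equivalence.*

*Proof.* For an even $E_\infty$-ring $B$, let $\mathrm{line}(B)$ be the connective spectrum of projective modules of rank one. The thick subcategory of $\mathcal C(Y_n|U)$ generated by the unit is the category of perfect $B^n(U)$-modules. The restriction of a twist to $Y_n|U$ is pulled back from $U$, so it lies in $\mathrm{line}(B^n(U))$. Hence unrigidified twists form the connective cover of $\lim_{R,U,n}\mathrm{line}(B^n(U))$.

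There is a natural fibre sequence of spectra
$$\Sigma\tau_{\ge1}gl_1B\to\mathrm{line}(B)\to\mathrm{line}(\pi_0B).$$
The Postnikov layers of its first term are $\Sigma^{2j+1}\pi_{2j}B$. Take the limit over $R,U,n$, using Proposition 3.1 and flat descent. Then take the fibre of restriction to the trivial group. Rigidified classical line bundles have no automorphisms, because $f_*\mathcal O_{X_H}=\mathcal O_{\mathcal M}$. ∎

**Proof of Theorem A, except part 2.** A weighted projective stack satisfies $Rf_*\mathcal O=\mathcal O$ over any base. So $F_G=0$.

A line bundle on $\mathbb P_G$ extends equivariantly over the product of the affine cones, since the removed locus has codimension at least 2. It is therefore $\mathcal O(k)$ tensored with a bundle from $\mathcal M$. Hence $\mathrm{Tw}(G)\simeq H^4(BG;\mathbb Z)$ as spectra.

Write $\mathcal L_k$ for the twist of level $k$. The level of a twist is read off from its Néron–Severi class on $E_T$. This gives naturality in $G$, and also the equivalence $\mathcal L(V)\simeq\mathcal L_{p_1(V)/2}$. ∎

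**Corollary 3.3.** *Let $\mathbf E$ be the Morava E-theory of a supersingular curve over $\overline{\mathbb F}_p$, for any prime $p$. Then $\mathbf E^*(BG)$ is even and equals $\mathbf E^*(BT)^W$.*

*Proof.* Proposition 3.1 is preserved by the flat base change to $\mathbf E$. Choose $U$ containing the origin, and put $S=(\pi_0B^0)^W$. The stack $\mathbb P_G$ is tame, so $\pi_0B^\bullet$ is a resolution of $S$.

Let $\hat S$ be the completion at the origin of the special fibre. The Bruhat filtration gives $\mathbf E^0((G/T)^n_{hT})=\pi_0B^n\otimes_S\hat S$, with no odd cohomology. Since $\hat S$ is flat over $S$, the descent spectral sequence for $BT\to BG$ collapses to $\hat S=\mathbf E^0(BT)^W$. ∎

## 4. Proof of Theorem B

Over an affine étale base, Proposition 3.1 gives a multiplicative spectral sequence
$$H^s(\mathbb P_G,\mathcal O(k)\otimes\omega^t)\Rightarrow\pi_{2t-s}\Gamma(\mathcal L_k).$$
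On $\mathbb P(a_0,\dots,a_r)$, the cohomology of $\mathcal O(k)$ is locally free of finite rank. It lies in degree 0 for $k\ge0$, vanishes for $-h<k<0$, and lies in degree $r$ for $k\le-h$. The group $H^r(\mathcal O(-h))$ has rank one, and the products into it are perfect pairings.

The spectral sequence is thus concentrated on one line. This proves part 2 and the first two assertions of part 1.

Now let $k>0$. The Tate curve is flat over $\mathcal M$. So by (T1), the pullback of $\mathcal V_k$ consists of the series in $\mathbb Z[\hat T]((q))$ that are invariant under the affine Weyl group at level $k$. These have a basis of orbit sums $m_\mu$, indexed by the weights $\mu$ in the level $k$ alcove. We normalize $m_\mu$ to contain $e^\mu$ with coefficient 1.

Normalize $\chi_\lambda$ to begin at $q^0$. It is invariant under the affine Weyl group. Its coefficient on $m_\mu$ is its coefficient of $e^\mu$, which lies in $\mathbb Z[[q]]$. Modulo $q$, this is the multiplicity of $\mu$ in the irreducible $G$-module of highest weight $\lambda$. The matrix of coefficients is unitriangular modulo $q$, hence invertible. This proves part 1.

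For part 3, localize at a prime $p$. Use the étale cover $\mathcal M_1(3)$ of degree 8 if $p=2$, the cover $\mathcal M_1(2)$ of degree 3 if $p=3$, and $\mathcal M$ itself otherwise. Each is tame with affine coarse space, so it has no higher quasi-coherent cohomology. A section of $\mathcal V_k\otimes\omega^j$ therefore lifts to a homotopy class on the cover. The transfer of that class lifts the section multiplied by 8, 3 or 1 respectively. ∎

## 5. Lattices

Spectral line bundles on $E_T$ are not determined by classical ones. We get around this by using the uniqueness already proved for simply connected groups.

**Lemma 5.1.** *For tori there is a natural homomorphism $b\mapsto\mathcal L_b$ from symmetric bilinear forms to $\pi_0\mathrm{Tw}(T)$, with $\mathcal L_{\chi\otimes\chi}=\mathcal L(\chi)$.*

*Proof.* The group of forms is Whitehead's $\Gamma(\hat T)$ [Wh]. It has generators $\gamma(\chi)=\chi\otimes\chi$, and relations $\gamma(-\chi)=\gamma(\chi)$ and
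$$\gamma(x)+\gamma(y)+\gamma(z)+\gamma(x+y+z)=\gamma(x+y)+\gamma(x+z)+\gamma(y+z).$$
The twists $\mathcal L(\chi)$ satisfy the first relation, because $\chi$ and $-\chi$ are isomorphic as real representations.

For the second, consider the map $T\to SU(4)=\mathrm{Spin}(6)$ with weights $x,y,z,-x-y-z$. The two sides are the restrictions of $\mathcal L(\mathbb C^4)$ and $\mathcal L(\mathbb R^6)$. Both representations have level 1, so the two twists are equivalent by Theorem A. ∎

Write $M(b)=M(T,\mathcal L_b)$.

**Proposition 5.2.** *If $L$ is positive definite and unimodular of rank $r$, then $M(L)\simeq\Sigma^{-2r}\mathrm{TMF}$. A generator has character $\pm\vartheta_L/\eta(q)^{3r}$.*

*Proof.* For the first claim we follow the cancellation argument of [GKMP]. We have $M(b\oplus b')\simeq M(b)\otimes M(b')$. On $E$ we have $Rf_*\mathcal O(e)=\mathcal O$, and $Rf_*\mathcal O(-e)$ is invertible. So $M(\langle1\rangle)\simeq\Sigma^{-2}\mathrm{TMF}$, and $M(\langle-1\rangle)$ is invertible. Now cancel in the isomorphism
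$$L\oplus\langle1\rangle\oplus\langle-1\rangle\cong\langle1\rangle^{r+1}\oplus\langle-1\rangle .$$

A generator gives a nowhere vanishing section of the line bundle $f_*\Theta_L\otimes\omega^{-r}$ on $\mathcal M$. By (T1) and the congruence $w^2\equiv r\pmod 8$, the series $\vartheta_L/\eta(q)^{3r}$ generates this bundle over $\mathbb Z((q))$. So the character is $u\,\vartheta_L/\eta(q)^{3r}$ for some $u\in\mathbb Z((q))^\times$.

Over the upper half plane, $\vartheta_L/\eta(q)^{3r}$ is also a nowhere vanishing section of this line bundle. By the theta transformation law it has weight $-r$, up to a character of finite order. So a power of $u$ is a modular function with no zeros or poles away from the cusp. Hence $u$ is constant, and $u=\pm1$. ∎

**Lemma 5.3.** *If $G$ is simply laced, then $\mathcal L_1|_T\simeq\mathcal L_{b_1}$.*

*Proof.* In types $A$ and $D$, level 1 comes from a representation, so this follows from Theorem A(1). Types $E_6$ and $E_7$ follow from $E_8$ by restriction.

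Let $G=E_8$, and let $d\in\pi_0\mathrm{Tw}(T)$ be the difference of the two twists. Its classical line bundle is trivial. By Lemma 3.2, $d$ lies in the subgroup $\pi_0F_T$.

The homomorphisms $\mathrm{Spin}(16)\to E_8$ and $SU(9)\to E_8$ preserve level 1. So $d$ vanishes on their maximal tori, which cover $T$ with degrees 2 and 3. Hence $[2]^*d=[3]^*d=0$.

Choose integers with $2^mu_m+3^mv_m=1$, and put
$$\phi=1-\prod_{m=1}^8\big(1-u_m[2]^*-v_m[3]^*\big).$$
This polynomial has no constant term, so $\phi(d)=0$. On the other hand, $[n]^*$ acts on $R^mf_*\mathcal O_{E_T}$ by $n^m$. So $\phi$ is the identity on these sheaves for $1\le m\le8$. It is therefore an equivalence on every layer of $F_T$, and hence on $F_T$. Thus $d=0$. ∎

**Proof of Theorem C.** Let $G$ be simply laced, with root lattice $Q$. The group $W$ acts trivially on $Q^*/Q$, so all theta functions of level 1 are $W$-invariant. The ample bundle $\Theta$ has no higher cohomology. By the spectral sequence of §4 and Lemma 5.3, restriction is an equivalence
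$$M(G,1)\simeq M(Q).$$

Apply this to $G_L$. Define $\theta_L$ by restricting the generator of $M(L)$ along $Q\subset L$, with the sign chosen to give the stated character.

For $L=E_8$ we have $Q=L$, so $\theta_L$ is a generator. Its character at the identity is $c_4/\Delta$, so it lifts $e_8$. ∎

The class $\theta_{E_8}$ also lifts the $SU(2)$-equivariant class of [TY]. Indeed, the sequence $SU(2)_+\to S^0\to S^{\mathbb C^2}$ gives a cofibre sequence
$$\Sigma^{-4}\mathrm{TMF}\to M(SU(2),1)\to\mathrm{TMF}.$$
The groups $\pi_{-12}\mathrm{TMF}$ and $\pi_{-16}\mathrm{TMF}$ are torsion-free, and $\pi_{-15}\mathrm{TMF}$ is torsion. So $\pi_{-16}M(SU(2),1)$ is torsion-free, and its elements are determined by their characters. The two characters agree.

## 6. Borel completion and the map to $KO((q))$

Let $R$ be $\mathrm{TMF}$ or the $E_\infty$ $\mathrm{TMF}$-algebra $KO((q))$ [HL]. Put $g=gl_1R$, and let $j:bspin\to\Sigma g$ be the J-homomorphism.

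The $E_\infty$ string orientation [AHR] is a factorization $j\simeq t\circ\frac{p_1}2$ through $\Sigma^4H\mathbb Z$. The map $t$ is the twist of [ABG]. For $KO((q))$ we take $t=0$, using the Witten orientation of spin bundles. That orientation is $E_\infty$: it is the Atiyah–Bott–Shapiro orientation modified by the symmetric monoidal operation $\bigotimes_m\mathrm{Sym}_{q^m}$. In both cases, the Euler class over the Tate curve is $\prod\sigma(e^{\chi_i})$.

**Lemma 6.1.**

(a) *Let $\mathcal P=F(H\mathbb Z,\Sigma g)$. Then $\pi_4\mathcal P$ is torsion-free, and $\pi_i\mathcal P$ is rational for $i>4$.*

(b) *For $m\ge3$, a rationally null map $X=\Sigma^{2m}ku\to g$ is null.*

*Proof.* By [AHR, Theorem 4.11], the fibre of $g_{(p)}\to L_2g$ has no homotopy above degree 2. Since $H\mathbb F_p$ is $L_2$-acyclic, $F(H\mathbb F_p,\Sigma g)$ has no homotopy above degree 3. This spectrum is the fibre of $p:\mathcal P\to\mathcal P$, which proves (a).

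For (b) we follow the method of [AHR]. The odd homotopy groups of $R$ are bounded torsion, and the even ones contain no nonzero divisible subgroup. So $F(H\mathbb Q,g)$ has no homotopy in positive even degrees. Hence $[X,g]$ injects into $\prod_p[X,g^\wedge_p]$.

Since $X$ is 5-connected, we may replace $g^\wedge_p$ by $L_{K(1)\vee K(2)}g$. The spectrum $X$ is $K(2)$-acyclic. Chromatic fracture and the Bousfield–Kuhn equivalences $L_{K(i)}g\simeq L_{K(i)}R$ give an exact sequence
$$[\Sigma X,L_{K(1)}L_{K(2)}R]\to[X,g_p^\wedge]\to[X,L_{K(1)}R].$$
Let $Y$ be either of the two outer targets. It suffices to show that $Y^*(ku)$ is even and is detected rationally.

Choose a finite complex $Z$, with even cells and bottom cell $S^0$, such that $R_{(p)}\wedge Z$ is a Landweber exact ring spectrum. For $KO((q))$ take $C\eta$. For $\mathrm{TMF}$ take $S^0$ if $p\geq 5$, and otherwise the complexes giving $\mathrm{TMF}_1(3)$ and $\mathrm{TMF}_1(2)$ [Ma].

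The spectrum $F(ku,Y)$ is a $ku$-module, so it is a retract of $F(ku,Y)\wedge Z=F(ku,Y\wedge Z)$. We may therefore assume that $Y$ is $K(1)$-local and Landweber exact.

Then $Y_*(ku)$ is even and torsion-free. Modulo $p$ it is a countable union of finite étale faithfully flat extensions of $Y_*/p$, so it is projective. Hence $Y^*(ku)=\mathrm{Hom}_{Y_*}(Y_*ku,Y_*)$, which is even and detected rationally. ∎

Let $G$ be simple, and let $\tau\in H^4(BG;\mathbb Z)$ be level 1. Restricting twists to the space $BG$ gives a map of spectra $H\mathbb Z=\mathrm{Tw}(G)\to F(BG,\Sigma g)$. Write its adjoint as $\ell_G:H\mathbb Z\wedge BG\to\Sigma g$.

**Proposition 6.2.** *The maps $\ell_G$ and $t\circ\tau$ from $H\mathbb Z\wedge BG$ to $\Sigma g$ are homotopic.*

*Proof.* First let $G=SU(n)$, with standard representation $V$. The assignment $U\mapsto\mathcal L(U\otimes(V-n))$ is a map of spectra $ku\to\mathrm{Tw}(G)=H\mathbb Z$. It is necessarily the truncation map.

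So $\ell_G$ and $t\circ\tau$ are two factorizations, through $H\mathbb Z\wedge BG$, of the same map
$$ku\wedge BG\to bspin\xrightarrow{j}\Sigma g .$$
Their difference is measured by a map $\psi:bu\wedge BG\to g$, where $bu=\tau_{\ge2}ku$. Its source is a wedge of spectra $\Sigma^{2m}ku$ with $m\geq3$. By Lemma 6.1(b), it suffices to show that $\psi$ is rationally null.

We can check this on $\mathbb{CP}^m\times BT$ for all $m$, over the Tate curve. There $\psi$ is the ratio of two Thom classes of $(\xi-1)\otimes(V-n)$, where $\xi$ is the tautological line. Each of them extends to a trivialization of the Thom sheaf over the whole of $\mathrm{Spec}\,KU((q))^0(\mathbb{CP}^m)\times E_T$, normalized along the origin of $E_T$:

- The first extends by construction, since it comes from a family of trivializations of twists.
- The second is given by $\prod_i\sigma(e^{x+z_i})/\big(\sigma(e^x)\sigma(e^{z_i})\big)$. This is an elliptic function, because $\sum z_i=0$.

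Units are constant along $E_T$, so the two trivializations agree. This proves the case $G=SU(n)$.

For general $G$, choose $\rho:G\to SU(n)$ of level $N>0$. Pulling back gives a homotopy $N\ell_G\simeq N(t\circ\tau)$. Since $\mathcal P$ is an $H\mathbb Z$-module and $BG$ is 3-connected,
$$\pi_sF(BG,\mathcal P)=\prod_{i\ge4}H^i(BG;\pi_{i+s}\mathcal P).$$
By Lemma 6.1(a), this group is torsion-free for $s=0$ and rational for $s>0$. So multiplication by $N$ is an inclusion of components of the mapping space. Hence there is a unique homotopy $\ell_G\simeq t\circ\tau$ whose $N$th multiple is the given one. ∎

For $R=\mathrm{TMF}$ this proves Theorem A(2), after summing over the simple factors.

For $R=KO((q))$ it trivializes all the Borel twists, symmetric monoidally in $k$. We obtain a map of $E_\infty$-rings
$$\Phi:\bigoplus_kM(G,k)\to KO((q))^{BG},$$
which extends the usual map at the base point.

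**The complexification of $\Phi$ is the character.** For $SU(n)$, both are defined by the Witten Thom class. For general $G$, the two trivializations over $BT$ have the same $N$th power and agree at the base point. So they are equal.

If $4\mid n$, complexification is injective on $KO^n_G(\mathrm{pt})$. By Atiyah–Segal completion and the Artin–Rees lemma, it is then injective on $KO((q))^n(BG)$. In these degrees the character determines the image under $\Phi$.

## 7. Vertex superalgebras

### 7.1 Cases of (C2)

**Lattices.** The canonically twisted module of the lattice VOSA $V_L$ is $V_{L+w/2}$. Its supercharacter is $\vartheta_L/\eta(q)^r$. So $\theta_L$ has the character predicted by (C2), and for even $r$ the identity holds in $KO((q))^{2r}(BG_L)$. Any other affine subalgebra $\hat{\mathfrak g}_k\subset V_L$ comes from a homomorphism $G\to G_L$, and we pull $\theta_L$ back along it.

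**Arbitrary VOAs.** Let $\mathbb V$ be a strongly rational holomorphic VOA of central charge $c$ containing $\hat{\mathfrak g}_k$. By [KM], $\eta(q)^{-2c}\,\mathrm{ch}\,\mathbb V$ is a $W$-invariant Jacobi form of weight $-c$ and level $k$, meromorphic at the cusp. Its coefficients are integers. By the $q$-expansion principle it lies in $H^0(\mathcal M,\mathcal V_k\otimes\omega^{-c})$. By Theorem B(3), 24 times this form lifts to $\pi_{-2c}M(G,k)$.

**Central charge $31/2$.** The affine algebra of $E_8$ has three irreducible modules at level 2, with lowest spaces of dimensions $1$, $3875$ and $248$. The VOSA $\mathbb V_{E_8,2}$ is the sum of the first two. Its twisted sector is given by the third, with character $\chi_{248}=\mathbf{248}+O(q)$ and conformal weight $15/16$. So (C2) predicts a class with the following image.

**Proposition 7.1.** *There is a class $x\in\pi_{-31}M(E_8,2)$ with*
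$$\Phi(x)=\eta\cdot q^{-1}\prod_m(1-q^m)^{-31}\,\chi_{248}.$$

*Proof.* We refine the non-equivariant construction of [TY, §4.1]. Let $x$ be the cup-one square of $\theta=\theta_{E_8}$ in the $E_\infty$-ring $\bigoplus_kM(E_8,k)$. The two conventions for this operation differ by $\eta\theta^2$.

In $KO$-theory, the total square of $u$ is $\mathrm{Sym}^2u+\lambda^2u\otimes\mathrm{sgn}$. So for one of the two conventions we have $\Phi(x)=\eta\,\lambda^2(\Phi\theta)$. Here $\Phi\theta=a\chi$, where $a=q^{-1}\prod(1-q^m)^{-16}$ and $\chi=1+\mathbf{248}\,q+\cdots$ is the basic character.

Since $a(q^2)\equiv a(q)^2\pmod 4$, we have $\lambda^2(a\chi)\equiv a^2\lambda^2\chi\pmod 2$.

The tensor square of the basic representation is a sum of three terms [KW]. They are the modules with lowest spaces $\mathbf 1,\mathbf{3875},\mathbf{248}$, tensored with the Ising modules of weights $0,\frac12,\frac1{16}$. Their lowest spaces are symmetric, symmetric and antisymmetric respectively. So
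$$\lambda^2\chi=q\prod_m(1+q^m)\,\chi_{248}.$$
Multiplying by $a^2$ and reducing modulo 2 gives the formula. ∎

### 7.2 Proof of Theorem D

We use these facts about $\pi_*\mathrm{TMF}$ from [BR], collected in [TY, App. C].

- **(H1)** The groups $A_{-n}$ are as in the table below, and $\pi_{-26}\mathrm{TMF}=\pi_{-27}\mathrm{TMF}=0$.
- **(H2)** For $n=28,30,31,32$, every nonzero element of $\Phi(\pi_{-n}\mathrm{TMF})$ has a pole of order at least 2 in $q$.
- **(H3)** The elements of $\Phi(\pi_{-24}\mathrm{TMF})$ with at most a simple pole are the multiples of $24/\Delta$. The only such element of $\Phi(\pi_{-23}\mathrm{TMF})$ is zero.

Three of the four VOSAs come from odd unimodular lattices:

- $(E_7^2)^+$, with glue vector $[1,1]$;
- $A_{15}^+$, with glue vector $[4]$;
- $(D_8^2)^+$, with glue vectors $[s,v]$ and $[v,s]$.

In each case the shortest vectors of $L+w/2$ have norm $(r-8)/4$, so the character begins at $q^{-1}$. They lie in the classes $[1,0],[0,1]$ in the first case, $[2],[14]$ in the second, and $[v,v],[c,0],[0,c]$ in the third.

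Let $x_n$ be the class $\theta_L$, or the class of Proposition 7.1 when $n=31$.

| $n$ | VOSA | $G$ and level | coefficient of $q^{-1}$, up to sign | $A_{-n}$ |
|---|---|---|---|---|
| 28 | $(E_7^2)^+$ | $E_7^2$, 1 | $\mathbf{56}-\mathbf{56}'$ | $\mathbb Z/2$ |
| 30 | $A_{15}^+$ | $SU(16)$, 1 | $\Lambda^2-\overline{\Lambda^2}$ | $\mathbb Z/2$ |
| 31 | $\mathbb V_{E_8,2}$ | $E_8$, 2 | $\eta\cdot\mathbf{248}$ | $\mathbb Z/2$ |
| 32 | $(D_8^2)^+$ | $\mathrm{Spin}(16)^2$, 1 | $\mathbf{16}\otimes\mathbf{16}'-\mathbf{128}-\mathbf{128}'$ | $\mathbb Z/3$ |

Let $\bar x_n\in\pi_{-n}\mathrm{TMF}$ be the underlying non-equivariant class.

**Step 1: $\bar x_n$ lies in $A_{-n}$.** For $n\ne30$, the series $\Phi(\bar x_n)$ has at most a simple pole. It vanishes by (H2).

For $n=30$, restrict the generator of $M(L)$ to the 2-sphere in $BT$ given by a vector $v\in L$ of odd norm. The twist on this sphere is $\eta$. So we get a class in $\mathrm{TMF}^{30}(C\eta)$ extending $\bar x_{30}$.

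Rationally this class is a modular form of weight $-14$, namely the derivative of the character along $v$. It has at most a simple pole, so it is zero. The group $KO((q))^{30}(C\eta)\cong\mathbb Z((q))$ is torsion-free, so the image of the class there vanishes. Hence $\Phi(\bar x_{30})=0$.

**Step 2: $\bar x_n$ is nonzero.** The idea of detecting torsion through an equivariant character comes from [TY, §4.5]. We use cells in place of their eta invariants.

Let $X\to BG$ be a finite complex with one top cell, of dimension $m$. Suppose that the Borel completion of $x_n$ vanishes on the lower skeleton. Then $\Phi(x_n)|_X$ is pulled back from $\Phi(y)$ for some $y\in\pi_{m-n}\mathrm{TMF}$.

Assume that $\bar x_n=0$. In each case we find such an $X$ for which $y$ contradicts (H3). Below, $SU(2)$ always maps in as a root subgroup, and $z=[\mathbb C^2]-2$.

*The case $n=28$.* Take the generator $S^4\to BSU(2)$, mapping to the first factor. There $\mathbf{56}-\mathbf{56}'=12z$. So $\Phi(y)=\pm12q^{-1}+\cdots$ in degree $-24$, contradicting (H3).

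*The case $n=30$.* Take the 6-skeleton of $BSU(16)$, which has cells of dimensions $0,4,6$. The class vanishes on the 4-skeleton because $\pi_{-26}\mathrm{TMF}=0$. We have
$$\mathrm{ch}_3(\Lambda^2-\overline{\Lambda^2})=24\,\mathrm{ch}_3(\mathbb C^{16})=12c_3.$$
Since $c_3$ generates $H^6$, we again get $\Phi(y)=\pm12q^{-1}+\cdots$ in degree $-24$.

*The case $n=31$.* Take $\mathbb{HP}^2\to BSU(2)$. The class vanishes on $S^4$ because $\pi_{-27}\mathrm{TMF}=0$. The group $\widetilde{KO}(\mathbb{HP}^2)$ has basis $2z,z^2$, and $z^2$ comes from the generator on the top cell. Since $\mathbf{248}=248+60z+z^2$, we have $\eta\cdot\mathbf{248}=\eta z^2$. The top cell injects in this degree, because $\pi_6KO=0$. So $\Phi(y)=\eta q^{-1}+\cdots$ in degree $-23$, contradicting (H3).

*The case $n=32$.* Localize at 3 and take $S^4\times S^4\to BSU(2)^2$, with one sphere for each factor. The restrictions to the two 4-spheres lie in the torsion-free group $\pi_{-28}\mathrm{TMF}_{(3)}$. They vanish by (H2). The coefficient of $q^{-1}$ is
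$$(16+2z)(16+2z')-(128+32z)-(128+32z')=4zz'.$$
So $\Phi(y)=\pm4q^{-1}+\cdots$ in degree $-24$. This contradicts (H3), since $3\nmid4$.

Thus each $\bar x_n$ is a nonzero element of the group $A_{-n}$, which has prime order. So it is a generator. ∎

## References

- [ABG] M. Ando, A. Blumberg, D. Gepner, *Twists of K-theory and TMF*, Proc. Sympos. Pure Math. 81 (2010).
- [AHR] M. Ando, M. Hopkins, C. Rezk, *Multiplicative orientations of KO-theory and of the spectrum of topological modular forms*, preprint (2010).
- [An] M. Ando, *Power operations in elliptic cohomology and representations of loop groups*, Trans. Amer. Math. Soc. 352 (2000).
- [Bo] A. Borel, *Sous-groupes commutatifs et torsion des groupes de Lie compacts connexes*, Tôhoku Math. J. 13 (1961).
- [BR] R. Bruner, J. Rognes, *The Adams Spectral Sequence for Topological Modular Forms*, AMS (2021).
- [Da] D. Davis, *The elliptic Grothendieck–Springer resolution as a simultaneous log resolution of algebraic stacks*, arXiv:1908.04140.
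- [FC] G. Faltings, C.-L. Chai, *Degeneration of Abelian Varieties*, Springer (1990).
- [Ga] N. Ganter, *The elliptic Weyl character formula*, Compos. Math. 150 (2014).
- [GKMP] S. Gukov, V. Krushkal, L. Meier, D. Pei, *A new approach to (3+1)-dimensional TQFTs via topological modular forms*, arXiv:2509.12402.
- [GLP] D. Gepner, S. Linskens, L. Pol, *Global 2-rings and genuine refinements*, arXiv:2407.05124.
- [GM] D. Gepner, L. Meier, *On equivariant topological modular forms*, Compos. Math. 159 (2023).
- [Gr] I. Grojnowski, *Delocalised equivariant elliptic cohomology*, LMS Lecture Notes 342 (2007).
- [HL] M. Hill, T. Lawson, *Topological modular forms with level structure*, Invent. Math. 203 (2016).
- [HM] G. Höhn, S. Möller, *Classification of self-dual vertex operator superalgebras of central charge at most 24*, arXiv:2303.17190.
- [KM] M. Krauel, G. Mason, *Jacobi trace functions in the theory of vertex operator algebras*, Commun. Number Theory Phys. 9 (2015).
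- [KW] V. Kac, M. Wakimoto, *Modular and conformal invariance constraints in representation theory of affine algebras*, Adv. Math. 70 (1988).
- [Lo] E. Looijenga, *Root systems and elliptic curves*, Invent. Math. 38 (1976).
- [LS] Y. Li, H.-Y. Sun, *Global Green–Schwarz response on quaternionic sphere bundles*, arXiv:2611.12810.
- [Lu] J. Lurie, *A survey of elliptic cohomology*, Abel Symposia 4 (2009).
- [LY] Y.-H. Lin, M. Yamashita, *Topological elliptic genera I*, arXiv:2412.02298.
- [Ma] A. Mathew, *The homology of tmf*, Homology Homotopy Appl. 18 (2016).
- [MM] A. Mathew, L. Meier, *Affineness and chromatic homotopy theory*, J. Topol. 8 (2015).
- [TY] Y. Tachikawa, M. Yamashita, *Anderson duality of topological modular forms and its differential-geometric manifestations*, arXiv:2305.06196.
- [TYo] Y. Tachikawa, K. Yonekura, *On invariants of two-dimensional minimally supersymmetric field theories*, preprint (2025).
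- [TZ] Y. Tachikawa, H. Y. Zhang, *On a $\mathbb Z_3$-valued discrete topological term in 10d heterotic string theories*, SciPost Phys. 17 (2024).
- [Wh] J. H. C. Whitehead, *A certain exact sequence*, Ann. of Math. 52 (1950).
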